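\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\andim}{\operatorname{ANdim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subset}
\newcommand{\sq}{\sqsubseteq}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ov}{\overline}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Asymptotic dimension of a coarse median space\\
and finiteness of its rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every coarse median group has finite asymptotic
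dimension, and even finite Assouad--Nagata dimension. The same holds
for every connected graph of bounded valence with a coarse median.
No assumption on the rank is needed, because the rank turns out to be
finite automatically.
\end{abstract}

\section{Introduction}

Bowditch \cite{Bo1} singled out a structure shared by Gromov
hyperbolic groups, cubulated groups and mapping class groups. Each of
them has a {\em coarse median}, a ternary operation which on finite
subsets looks like the median of a CAT(0) cube complex up to a bounded
error. In all three cases the asymptotic dimension is finite, but for
different reasons. It has been an open problem whether the coarse
median alone forces this. We show that it does.

We identify a connected graph with its vertex set, equipped with the
path metric. The definitions are recalled in Sect.~\ref{sect:prelim}.

\begin{thm}\label{thm:main}
Let $X$ be a connected graph of bounded valence which admits a coarse
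median. Then
$$\asdim X\le\andim X<\infty.$$
In particular, every finitely generated coarse median group has finite
Assouad--Nagata dimension.
\end{thm}

The condition on the valence cannot simply be omitted: the infinite
dimensional real hyperbolic space is coarse median of rank one. For
graphs of arbitrary valence and of rank at most $n$ we prove that
$\andim X+1\le Q(n)(\asdim X+1)$, see Theorem~\ref{thm:general}.

Finiteness of the asymptotic dimension is due to Gromov for hyperbolic
groups \cite{Gr}, \cite{Ro}, to Wright for finite dimensional CAT(0)
cube complexes \cite{Wr}, to Bestvina, Bromberg and Fujiwara for
mapping class groups \cite{BBF}, and to Behrstock, Hagen and Sisto for
hierarchically hyperbolic groups \cite{BHS1}. Finiteness of the
Assouad--Nagata dimension follows from embeddings into products of
trees for mapping class groups \cite{Hu} and for colorable
hierarchically hyperbolic groups \cite{Pe}. Beyond the hyperbolic case,
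these proofs use hyperplanes or a system of projections to hyperbolic
spaces. For recent linear bounds in another class of nonpositively
curved complexes see \cite{BCGO}.

From the coarse median alone, \v Spakula and Wright \cite{SW} obtained
property~A. Arzhantseva, Niblo, Wright and Zhang \cite{ANWZ} improved
this to subexponential growth of the asymptotic dimension, which is the
best earlier result known to me. Both papers assume finite rank.
Theorem~\ref{thm:main} replaces the subexponential bound by a constant,
gives linear control of the diameters, and removes the assumption on
the rank.

Hierarchically hyperbolic groups are coarse median
\cite[Sect.~7]{BHS2}, and a group of finite Assouad--Nagata dimension
has Hilbert compression exponent~1 \cite{Ga}. This gives

\begin{cor}
Every hierarchically hyperbolic group has finite Assouad--Nagata
dimension. Every infinite coarse median group has Hilbert compression
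exponent~$1$.
\end{cor}

The plan of the proof parallels that of Buyalo's estimate of the asymptotic
dimension of a hyperbolic space by the capacity dimension of its
boundary \cite{Bu}, which was applied to curve graphs in \cite{BB}.
There a cone is cut into wide annuli. On each annulus a covering is
pulled back by the radial projection, and the contraction of that
projection produces a large Lebesgue number. In higher rank the radial
projection does not contract along flats, so metric annuli are useless.
The main task is to find sets that can replace them. For this we use a
filtration by rank which is a coarse version of Wright's rank vectors
of hyperplanes \cite{Wr}.

The paper is arranged as follows. Sect.~\ref{sect:prelim} sets up a
calculus in which points are treated as sets of walls. In
Sect.~\ref{sect:rank} we show that bounded valence implies finite rank.
Sect.~\ref{sect:gates} extends the calculus to arbitrary subsets of
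$X$. The annuli are constructed in Sect.~\ref{sect:annuli}, which is
the main part of the work. In Sect.~\ref{sect:radial} we define the
radial projections and deduce Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sect:prelim}

Throughout, $X$ is a connected graph with metric $d$, and
$\ov B_r(S)$ is the closed $r$-neighborhood of $S\sub X$. An
{\em $r$-chain} with $k$ steps is a sequence $x_0,\dots,x_k$ with
$d(x_i,x_{i+1})\le r$ for all $i$.

\subsection{Dimensions}

We say that a covering has {\em $r$-multiplicity} at most $m$ if every
set of diameter at most $r$ meets at most $m$ of its members. One has
$\asdim X\le m-1$ if for every $r>0$ there is a uniformly bounded
covering with this property. One has $\andim X\le m-1$ if in addition
its members can be taken of diameter at most $cr$, with $c$ independent
of $r$, see \cite{LS}. For a graph it suffices to consider large $r$.
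The same condition for small $r$ characterizes the capacity dimension
\cite[Sect.~3]{Bu}.

\subsection{Coarse medians}

A {\em median algebra} is a set with a ternary operation which is
isomorphic to a subset of a cube $\{0,1\}^I$ closed under the
coordinatewise majority. A {\em wall} is the partition into two sides
given by a homomorphism onto $\{0,1\}$. Two walls {\em cross} if each
side of one meets each side of the other. The {\em rank} of a finite
median algebra is the largest number of pairwise crossing walls. A pair
of elements separated by exactly one wall is an {\em edge} dual to that
wall. We use the following standard facts about finite median algebras,
see \cite[Sect.~4--6]{Bo1} for the background.
\begin{itemize}
\item[(a)] Any two elements are joined by a path of edges dual to the
walls separating them, each such wall being used once.
\item[(b)] If one side is chosen for each of several pairwise crossing
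walls, then the chosen sides have a common element.
\item[(c)] Every wall of a subalgebra of a finite cube is given by a
coordinate.
\item[(d)] The free median algebra on a finite set is finite. Its walls
correspond to the partitions of that set into two nonempty parts.
\end{itemize}

A {\em coarse median} on $X$ is a map $\mu:X^3\to X$ for which there
are a constant $K$ and a function $h$ with the following properties.
\begin{itemize}
\item[(M1)] The map $\mu$ is $K$-Lipschitz in each variable.
\item[(M2)] For every set $F\sub X$ of at most $p$ points there are a
finite median algebra $\Pi$ and maps $\pi:F\to\Pi$, $\lambda:\Pi\to X$
such that $\lambda$ commutes with the medians up to an error $h(p)$,
and $d(x,\lambda\pi x)\le h(p)$ for $x\in F$.
\end{itemize}
(The additive constant allowed in \cite{Bo1} is not needed in (M1),
since distances are integers.) The coarse median has {\em rank} at most
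$n$ if, for a suitable $h$, one can always take $\Pi$ of rank at most
$n$. A finitely generated group is coarse median if its Cayley graph
admits a coarse median.

We write $f\lesssim g$ if $f\le Cg+C$, and $f\asymp g$ if
$f\lesssim g\lesssim f$. The constants here and in $O(1)$ depend only
on $K$ and $h$, and from Sect.~\ref{sect:gates} on also on the rank.
Any further dependence is shown by a subscript.

\subsection{Points as sets of walls}\label{subsect:walls}

What follows is a convenient form of the usual approximation by finite
median algebras, cf.~\cite{Bo1}, \cite{Ze}, \cite{NWZ}.

A {\em configuration} is a sequence $F$ of $p$ points of $X$. Let $M$
be the free median algebra with one generator for each entry. We call
the walls of $M$ the walls of $F$. Fix once and for all a median
expression for each $t\in M$, and an edge $(s_\si,t_\si)$ dual to each
wall $\si$. Evaluating the expression by means of $\mu$ gives a point
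$t(F)\in X$. By (M1), (M2) and induction on the length of the
expression, $t(F)$ is within $O_p(1)$ of $\lambda(t(\pi F))$. Thus
$t\mapsto t(F)$ commutes with the medians up to $O_p(1)$.

The {\em weight} of a wall is $w(\si)=d(s_\si(F),t_\si(F))$. The
{\em size} $\|T\|$ of a set of walls is the sum of their weights. Let
$W(s,t)$ be the set of walls separating $s$ from $t$.

\begin{lem}\label{lem:size}
For $s,t\in M$ we have $d(s(F),t(F))\asymp_p\|W(s,t)\|$.
\end{lem}

\begin{proof}
If $(s',t')$ is an edge dual to $\si\in W(s,t)$, then taking the median
with $s'$ and $t'$ maps $\{s,t\}$ onto $\{s',t'\}$. Hence
$$d(s'(F),t'(F))\le K\,d(s(F),t(F))+O_p(1).$$
With $(s',t')=(s_\si,t_\si)$ this bounds $w(\si)$, and thus
$\|W(s,t)\|$, from above. With $(s,t)=(s_\si,t_\si)$ it shows that
every edge dual to $\si$ has length $\lesssim_p w(\si)$. The opposite
estimate then follows from (a).
\end{proof}

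If $F$ is enlarged to a configuration of length $p'$, a wall $\si$
splits into the walls that restrict to it. These form the set
$W(s_\si,t_\si)$ of the new configuration, so their total weight is
$\asymp_{p'}w(\si)$.

Fix a base point $o\in X$ and include it in all configurations.
{\em In formulas with $\cap$, $\cup$, $\sm$ and the symmetric
difference $\sd$, a point $x$ stands for the set of walls $W(o,x)$.}
The size of a formula is computed in the configuration formed by $o$
and the points occurring in it. As we have just seen, up to $\asymp$ it
can also be computed in any larger configuration of bounded length.

We call $T$ {\em negligible} if $\|T\|=O(1)$. We write $T\sq T'$ if
$T\sm T'$ is negligible, and $T\approx T'$ if $T\sq T'\sq T$. The symbol
$\sub$ keeps its exact meaning. Unless a subscript says otherwise, each
deduction involves boundedly many points and boundedly many such
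relations. By Lemma~\ref{lem:size},
$$d(x,y)\asymp\|x\sd y\|,\qquad
  \mu(x,y,z)\approx(x\cap y)\cup(y\cap z)\cup(z\cap x).$$
So the point $x\wedge y=\mu(o,x,y)$ satisfies
$x\wedge y\approx x\cap y$. If $x,x'\sq y$, then
$\mu(x,x',y)\approx x\cup x'$. Thus intersections, and unions taken
inside a given point, are represented by points. Furthermore,
\begin{equation}\label{eq:proj}
\mu(a,b,x)\sd\mu(a,b,x')\approx(a\sd b)\cap(x\sd x').
\end{equation}
None of the constants depends on $o$.

\begin{lem}\label{lem:path}
For $a,b\in X$ and $0\le t\le d(a,b)$ there is a point $u$ with
$a\sd u\sq a\sd b$ and $d(a,u)=t+O(1)$.
\end{lem}

\begin{proof}
Apply $\mu(a,b,\cdot)$ to a geodesic from $a$ to $b$. This gives a
$K$-chain whose ends are within $O(1)$ of $a$ and $b$. Choose $u$ on it
and use \eqref{eq:proj}.
\end{proof}

\subsection{Rank}

For a finite family of points $x_i$ we put
$x_i^*=x_i\sm\bigcup_{j\ne i}x_j$.

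\begin{lem}\label{lem:rank}
For $n\ge1$ the following are equivalent.
\begin{itemize}
\item[(i)] The rank of $\mu$ is at most $n$.
\item[(ii)] For every $p$ there is $e(p)$ such that no configuration of
length $p$ has $n+1$ pairwise crossing walls of weight greater than
$e(p)$.
\item[(iii)] The number $\min_i\|y\cap x_i^*\|$ is bounded uniformly in
$o,y,x_0,\dots,x_n\in X$.
\end{itemize}
\end{lem}

Walls of weight greater than $e(p)$ are called {\em heavy}.

\begin{proof}
Assume (i), and extend $\pi$ to a homomorphism $M\to\Pi$. If $s_\si$
and $t_\si$ have the same image, then $w(\si)=O_p(1)$. Otherwise $\si$
is the preimage of a wall of $\Pi$. Crossing preimages come from
crossing walls, and (ii) follows.

Assume (ii), and let $\Pi$ be the image of $M$ in the cube whose
coordinates are the heavy walls. Its rank is at most $n$ by (c). Send
an element of $\Pi$ to $t(F)$, where $t$ is any of its preimages. By
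Lemma~\ref{lem:size} the choice matters only up to $O_p(1)$. This
gives (i).

If all the sets $y\cap x_i^*$ are large, each contains a heavy wall.
The points $o,y,x_i,x_j$ show that these walls pairwise cross. Thus
(ii) implies (iii).

Finally, let $\si_0,\dots,\si_n$ be pairwise crossing walls of $F$, and
take an entry of $F$ as $o$. By (b), there is $t\in M$ separated from
$o$ by all these walls, and there is $t_i\in M$ separated from $o$ by
$\si_i$ but by no other $\si_j$. For $y=t(F)$ and $x_i=t_i(F)$ we get
$w(\si_i)\lesssim_{p,n}\|y\cap x_i^*\|$. Thus (iii) implies (ii).
\end{proof}

\section{Finiteness of the rank}\label{sect:rank}

\begin{thm}\label{thm:rank}
Every coarse median on a connected graph of bounded valence has finite
rank.
\end{thm}

A large $m$-dimensional cube should give $m$ different points near its
corner. The difficulty is that the cube is given only up to an error
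depending on $m$. We remove this error by the pigeonhole principle.

\begin{proof}
Let $m\ge2$, and suppose that there are points $o,y,x_1,\dots,x_m$ with
$\min_i\|y\cap x_i^*\|$ arbitrarily large. By Lemma~\ref{lem:rank} it
suffices to bound $m$. Choose points
$$c\approx_m y\cap\bigcup_{i<j}(x_i\cap x_j),\qquad
  b_i\approx_m c\cup(y\cap x_i).$$
Then $c\sd b_i\approx_m y\cap x_i^*$. {\em From now on take $c$ as the
base point.} We have $b_i\sq_m y$ and $\|b_i\cap b_j\|=O_m(1)$ for
$i\ne j$, while all the distances $d(c,b_i)$ are as large as we like.

Attach to every $v\in X$ the vector with entries
$v\wedge(b_i\wedge b_j)$, $i<j$. The entries are within $O_m(1)$ of
$c$. Hence the number of these vectors is at most some $J$, which
depends only on $m$, $K$, $h$ and the valence.

Let $\ell$ be large. For $0\le t\le J$, Lemma~\ref{lem:path} gives
points $u_{i,t}\sq b_i$ with $d(c,u_{i,t})=t\ell+O(1)$. Taking unions
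inside $y$, we find points $v_t\approx_m\bigcup_iu_{i,t}$. Then
$v_t\cap b_i\approx_m u_{i,t}$. Two of the points $v_0,\dots,v_J$, say
$v$ and $v'$, have the same vector. Therefore
$$\|(v\sd v')\cap b_i\cap b_j\|=O(1)\quad(i\ne j),\qquad
  \ell\lesssim_m\|(v\sd v')\cap b_i\|.$$
The first bound does not depend on $m$.

Put $a=v\wedge v'$ and $a_i=\mu(v,v',b_i)$. By \eqref{eq:proj},
$a\sd a_i\approx(v\sd v')\cap b_i$. Given a constant $t$, for large
$\ell$ we can apply Lemma~\ref{lem:path} to get points $z_i$ with
$a\sd z_i\sq a\sd a_i$ and $d(a,z_i)=t+O(1)$. If $z_i=z_j$ with
$i\ne j$, then $a\sd z_i\sq(v\sd v')\cap b_i\cap b_j$, so $t=O(1)$.
Hence for some $t$ depending only on $K$ and $h$ the points
$z_1,\dots,z_m$ are distinct. They lie in a ball of radius $t+O(1)$,
which bounds $m$.
\end{proof}

\section{Gates}\label{sect:gates}

In the rest of the paper $\mu$ has rank at most $n$, where $n\ge1$. The
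valence is arbitrary until Sect.~\ref{subsect:proofmain}. The next two
lemmas are versions of results of Bowditch on intervals \cite{Bo2} and
on convex hulls \cite{Bo3}. We prove them in the form needed below.

\begin{lem}\label{lem:packing}
For every $\La\ge1$ there is $k$ such that, for all sufficiently large
$r$, there are no points $u_1,\dots,u_k\sq y$ with
$r\le d(u_i,u_j)\le\La r$ for all $i\ne j$.
\end{lem}

\begin{proof}
In any configuration containing $y$, order the heavy walls belonging to
$y$ by inclusion of the sides containing $y$. Incomparable walls cross.
By Dilworth's theorem these walls split into $n$ totally ordered
families. The traces of the points of the configuration on one family
are totally ordered by inclusion.

Suppose that the points $u_i$ exist; $k$ is specified below. In each
family take the $u_i$ with the smallest trace and the $u_i$ with the
largest trace. Let $a$ represent the intersection of the former and $b$
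the union of the latter. Then $a\sq_k u_i\sq_k b$ for all $i$. Since
only $2n$ of the $u_i$ were used, $d(a,b)\le C\La r$ with $C$
independent of $k$.

Let $\ep>0$ and $\ell=\lceil2C\La/\ep\rceil$. For large $r$ there is an
$\ep r$-chain $a=v_0,\dots,v_\ell=b$. Add its points to the
configuration, and split the heavy walls of $y\cap b\sm a$ into $n$
totally ordered families. For each $u_i$ and each family, record the
number of indices $l$ for which the trace of $v_l$ is contained in that
of $u_i$. Take $k>(\ell+2)^n$. Then two of the points, $u$ and $u'$,
have the same records.

On each family the trace of $v_0$ is empty and that of $v_\ell$ is
full. If the traces of $u$ and $u'$ differ, then each trace of a $v_l$
is contained in both or contains both. So the trace of $u\sd u'$ lies
in $v_l\sd v_{l+1}$ for some $l$. Thus, up to size $O_{k,\ell}(1)$, the
set $u\sd u'$ is covered by $n$ sets $v_l\sd v_{l+1}$. This relation
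involves at most $2n+2$ points, whence
$$r\le d(u,u')\le C'\ep r+O_{k,\ell}(1)$$
with $C'$ independent of $k$ and $\ep$. For $\ep=1/(2C')$ this is
impossible when $r$ is large.
\end{proof}

\begin{lem}\label{lem:gate}
For every nonempty $S\sub X$ and every $x\in X$ there are a point
$g_S(x)$ and points $s_1,\dots,s_n\in S$ such that
$$g_S(x)\approx x\cap(s_1\cup\dots\cup s_n),\qquad
  x\cap s\sq g_S(x)\quad\text{for all }s\in S.$$
The constants do not depend on $S$ and $x$.
\end{lem}

\begin{proof}
For each $n$-tuple in $S$ let $g$ be a point representing
$x\cap(s_1\cup\dots\cup s_n)$, and put
$\delta(g)=\max_{s\in S}\|x\cap s\sm g\|$. This is an integer
$\lesssim d(o,x)$. Among these points choose $g_0$ with the least value
$\delta=\delta(g_0)$. We have to bound $\delta$.

Given $g_i$, choose $t_i\in S$ with $\|x\cap t_i\sm g_i\|\ge\delta$.
Add $t_i$ to the tuple defining $g_i$. By Lemma~\ref{lem:rank}(iii), one
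of these $n+1$ points can be discarded, and we obtain a tuple with
$g_{i+1}\approx g_i\cup(x\cap t_i)$.

For $i<j\le k$ we have $x\cap t_i\sq_k g_j$ and $g_0\sq_k g_j$. Also
$\|g_j\sm g_0\|\lesssim\delta$, because $g_j$ is defined by $n$ points
of $S$. Hence
$$\delta/C-O_k(1)\le d(g_i,g_j)\le C\delta+O_k(1)$$
with $C$ independent of $k$. Take $k$ from Lemma~\ref{lem:packing} for
$\La=4C^2$. Since $g_i\sq x$, that lemma with $r=\delta/(2C)$ gives
$\delta=O(1)$.
\end{proof}

We call $g_S(x)$ the {\em gate} of $x$ in $S$. The lemma implies
$y\cap g_S(x)\sq g_S(y)$ for all $x,y$. This allows us to use subsets
of $X$ in formulas. {\em In a formula containing points $x_1,\dots,x_p$,
a set $S$ stands for $\bigcup_ig_S(x_i)$,} and these gates are added to
the configuration. Then $x_i\cap S\approx g_S(x_i)$, and adding
boundedly many further points does not affect this. We shall measure
only formulas contained in a union of points, so $S$ enters only through
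such intersections. By Lemma~\ref{lem:gate},
\begin{equation}\label{eq:sets}
s\sq S\quad(s\in S),\qquad
\|x\cap S\sm S'\|\lesssim\sup_{s\in S}\|s\sm S'\|.
\end{equation}
In particular, $S\sub S'$ implies $x\cap S\sq S'$.

\begin{cor}\label{cor:meet}
To every nonempty bounded set $S\sub X$ one can assign a point
$\bigwedge S$ so that
\begin{itemize}
\item[(i)] $\bigwedge S\sq s$ and $d(\bigwedge S,s)\lesssim\diam S$ for
all $s\in S$;
\item[(ii)] $d(\bigwedge S,\bigwedge S')\lesssim t$ if the Hausdorff
distance between $S$ and $S'$ is at most $t$.
\end{itemize}
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:gate} to $x=o$, using a point $s_0\in S$ as the
base point, and let $\bigwedge S$ be the gate. In terms of the original
base point, $W(s_0,o)\cap W(s_0,s)=s_0\sm s$. So the lemma says that
$\bigwedge S\approx s_0\cap\dots\cap s_n$ and $\bigwedge S\sq s$ for all
$s\in S$. This gives (i). For (ii), choose $s_i'\in S'$ within $t$ of
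$s_i$. Then $\bigwedge S'\sm\bigwedge S\sq\bigcup_i(s_i'\sm s_i)$, which
has size $\lesssim t$. The other difference is treated symmetrically.
\end{proof}

\section{Annuli}\label{sect:annuli}

In an annulus of width $r$ in a hyperbolic space, an $r$-chain makes
very slow progress. This is the property that we reproduce.

\begin{thm}\label{thm:annuli}
There are an integer $Q=Q(n)$ and constants $\La,\ep>0$ with the
following property. For every sufficiently large $r$, the graph $X$ is
a union of $Q$ sets $X_j$ such that the ends of any $r$-chain in $X_j$
with at most $\ep r$ steps are at distance at most $\La r$.
\end{thm}

The proof is completed in Sect.~\ref{subsect:proofannuli}. We first
split the walls into layers of smaller rank. A long segment then either
has a long part in one layer, where induction applies, or passes
through many thin layers. In the second case it carries a coordinate
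which is well defined up to a bounded additive error.

\subsection{Enlargements of a set}

For $o\in A\sub X$ and $0\le N\le n$, let $A^{(N)}$ be the set of all
$y\in X$ such that
$$\min_{0\le i\le N}\|(y\sm A)\cap x_i^*\|\le L_N
  \quad\text{for all }x_0,\dots,x_N\in X.$$
Informally, $y$ has rank at most $N$ over $A$. The constants $L_N$ are
chosen in the next lemma.

\begin{lem}\label{lem:enlarge}
One can choose $L_n,\dots,L_0$, independently of $A$, so that the
following holds.
\begin{itemize}
\item[(i)] Each $A^{(N)}$ contains $\ov B_1(A)$ and all gates $g_A(x)$.
\item[(ii)] We have $A^{(n)}=X$, and $x\cap A^{(0)}\sq A$ for every $x$.
\item[(iii)] Let $N\ge1$, $A\sub A'$, $y\in A^{(N)}$ and $w\in X$. Then
$$y\cap w\sq(A')^{(N-1)}\qquad\text{or}\qquad y\cap A'\sq w\cup A.$$
\end{itemize}
\end{lem}

\begin{proof}
For the points $y$ listed in (i), the set $y\sm A$ is negligible. So
(i) holds when all $L_N$ are large. For large $L_n$ we have $A^{(n)}=X$
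by Lemma~\ref{lem:rank}(iii). If $y\in A^{(0)}$, then taking $x_0=y$
gives $\|y\sm A\|\lesssim L_0$. Together with \eqref{eq:sets} this
proves (ii).

For (iii) put $z=y\wedge w$. If $z\in(A')^{(N-1)}$, the first
alternative holds. Otherwise there are $x_1,\dots,x_N$ with
$\|(z\sm A')\cap x_i^*\|>L_{N-1}$ for all $i$. Consider the family
$u_0=g_{A'}(y)$, $u_i=x_i\wedge z$ for $1\le i\le N$. We have
\begin{align*}
(z\sm A')\cap x_i^*&\sq(y\sm A)\cap u_i^*\qquad(1\le i\le N),\\
y\cap A'\sm(w\cup A)&\sq(y\sm A)\cap u_0^*,
\end{align*}
with constants independent of the numbers $L_N$. Choose $L_{N-1}$ so
large compared with $L_N$ that the right hand sides in the first line
have size greater than $L_N$. Since $y\in A^{(N)}$, the right hand side
in the second line has size at most $L_N$. This is the second
alternative.
\end{proof}

\subsection{Tubes}\label{subsect:tubes}

Fix $N\ge1$ and a set $A\ni o$. Put
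$$B=A^{(N)},\qquad A_{-1}=A_0=A,\qquad
  A_{m+1}=A_m^{(N-1)}\quad(m\ge0).$$
The sets $A_m$ increase and exhaust $X$ by Lemma~\ref{lem:enlarge}(i).

A {\em tube} is a point of the form $x\wedge s$ with $x\in X$ and
$s\in B$. By Lemma~\ref{lem:gate}, for every $x$ we can fix $n$ tubes
whose union is $\approx x\cap B$. We call them the {\em tubes of $x$}.

Apply Lemma~\ref{lem:enlarge}(iii) to $s$ and $x\wedge w$. We find a
constant $c_0$ such that for every tube $y$, every $w\in X$ and every
$m\ge0$,
\begin{equation}\label{eq:dichotomy}
\|y\cap w\sm A_{m+1}\|\le c_0\qquad\text{or}\qquad
\|y\cap A_m\sm(w\cup A)\|\le c_0.
\end{equation}
We take $c_0$ so large that the first inequality holds whenever
$y\in A_{m+1}$. Let $\nu=\nu(w,y)$ be the least $m\ge0$ for which the
first inequality holds. If $\nu\ge1$, the second one holds for
$m=\nu-1$. In all cases we obtain
\begin{equation}\label{eq:sandwich}
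y\sm A_{\nu+1}\ \sq\ y\sm(w\cup A)\ \sq\ y\sm A_{\nu-1}.
\end{equation}

Next we define a coordinate along tubes. Put $E_0=A$,
$E_{t+1}=E_t^{(0)}$, and
$$\rho(x)=\min\{t:x\in E_t\},\qquad\tau_y(m)=\rho(g_{A_m}(y)).$$

\begin{lem}\label{lem:coordinate}
Let $y,y'$ be tubes and $0\le m\le m'$. Then
\begin{itemize}
\item[(i)] $|\tau_y(m')-\tau_y(m)|\lesssim\|y\cap A_{m'}\sm A_m\|$;
\item[(ii)] $\|y\cap A_{m'}\sm A_{m+1}\|\lesssim|\tau_y(m')-\tau_y(m)|$;
\item[(iii)] either $y\cap y'\sq A_{m+1}$, or
$|\tau_y(m)-\tau_{y'}(m)|=O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
We first check that for all $x,x'\in X$,
\begin{equation}\label{eq:rho}
\rho(x)-\rho(x')\lesssim\|x\sm(x'\cup A)\|.
\end{equation}
Let $t=\rho(x')$. Then $x\sm E_t\sq x\sm(x'\cup A)$. So the distance
from $x$ to $g_{E_t}(x)$ is $\lesssim\|x\sm(x'\cup A)\|$. By
Lemma~\ref{lem:enlarge}(i), this gate lies in $E_{t+1}$, and
$\ov B_l(E_{t+1})\sub E_{t+1+l}$ for every integer $l\ge0$. This proves
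\eqref{eq:rho}.

Assertion (i) follows by applying \eqref{eq:rho} in both directions.
If $y\cap y'\sm A_{m+1}$ is larger than a suitable constant, then
\eqref{eq:dichotomy} gives both $y\cap A_m\sq y'\cup A$ and
$y'\cap A_m\sq y\cup A$. Thus $(g_{A_m}(y)\sd g_{A_m}(y'))\sm A$ is
negligible, and (iii) follows from \eqref{eq:rho} as well.

For (ii) put $e_t=g_{E_t}(y)$. By Lemma~\ref{lem:enlarge}(i),(ii) we
have $\rho(e_t)\le t+1$ and $d(e_t,e_{t+1})=O(1)$. If the second
inequality in \eqref{eq:dichotomy} holds for $w=e_t$, then
\eqref{eq:rho} gives $\tau_y(m)<t+c_1$ for an integer constant $c_1$.
Take $t=\max\{0,\tau_y(m)-c_1\}$. Then $e_t\sq A_{m+1}$: for $t>0$ this
is the first inequality in \eqref{eq:dichotomy}, and for $t=0$ it holds
because $E_0=A$. Take $t'=\max\{t,\tau_y(m')\}$. Then
$g_{A_{m'}}(y)\in E_{t'}$, so $y\cap A_{m'}\sq e_{t'}$. Hence
$y\cap A_{m'}\sm A_{m+1}\sq e_{t'}\sm e_t$. By the triangle inequality
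in $X$,
$$d(e_t,e_{t'})\lesssim t'-t\lesssim|\tau_y(m')-\tau_y(m)|,$$
and (ii) follows.
\end{proof}

\subsection{Phases}

Put $q_0=0$, $q_N=n(2q_{N-1}+13)$ and $Q=q_n+1$. We call a pair of
points $(z,x)$ {\em $r$-short} if $\|x\sm z\|\le r$.

\begin{pro}\label{pro:phases}
For every $N\in\{0,\dots,n\}$ there is a constant $C_N$ with the
following property. Given $A\ni o$ and $r\ge1$, one can assign to each
$r$-short pair a set of {\em phases} $P(z,x)\sub\Z/Q\Z$, with at most
$q_N$ elements, so that the following holds. Let $j\in\Z/Q\Z$ and
$u,v\in X$, and suppose that
$$Z=(v\sm u)\cap A^{(N)}\sm A$$
has size at least $C_Nr$. Then there are points $u',v'$ such that
$T=v'\sm u'$ satisfies
\begin{itemize}
\item[(i)] $T\sq Z$ and $\|T\|\ge r$;
\item[(ii)] $T\cap x\sm z$ is negligible for every $r$-short pair
$(z,x)$ with $j\notin P(z,x)$.
\end{itemize}
The implicit constants do not depend on $A$ and $r$.
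\end{pro}

\begin{proof}
For $N=0$ the set $Z$ is negligible by Lemma~\ref{lem:enlarge}(ii). So
for large $C_0$ there is nothing to prove.

Let $N\ge1$. We use the notation of Sect.~\ref{subsect:tubes}, and in
formulas we abbreviate the {\em layer} $A_{m+1}\sm A_m$ by $D_m$. Put
$$r'=\kappa_0r,\qquad\theta=\kappa_1r',\qquad R=\kappa_2\theta,
  \qquad C_Nr=\kappa_3R.$$
The constants $\kappa_0,\dots,\kappa_3$ are chosen in this order, each
sufficiently large, independently of $A$ and $r$. Let $P_m$ be the
assignment given by the induction hypothesis for $N-1$, $A_m$ and $r'$,
and let $P_{-1}$ be empty.

\smallskip
{\em Definition of the phases.}
Let $(z,x)$ be $r$-short, let $y$ be a tube of $x$, and let
$\nu=\nu(z,y)$. Since $y\sq x$, for large $\kappa_0$ the pair $(z,y)$
is $r'$-short, and by \eqref{eq:sandwich}
\begin{equation}\label{eq:top}
\|y\sm A_m\|\le r'\qquad\text{for all }m\ge\nu+1.
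\end{equation}
We let $y$ contribute to $P(z,x)$ the sets $P_{\nu-1}(z,y)$ and
$P_\nu(z,y)$, together with the residues of all integers $i$ such that
\begin{equation}\label{eq:phase}
|iR-\tau_y(m)|\le R\qquad\text{for some }m\ge\max\{0,\nu-2\}.
\end{equation}
Each of the values $m=\nu-2,\nu-1,\nu$ gives at most three integers. By
\eqref{eq:top} and Lemma~\ref{lem:coordinate}(i), the numbers
$\tau_y(m)$ with $m\ge\nu+1$ lie in an interval of length $R$, so they
give at most four more. Since $x$ has $n$ tubes, $P(z,x)$ has at most
$q_N$ elements.

\smallskip
Now let $j,u,v$ be given. For one of the tubes $y$ of $v$, the set
$$Y=y\sm(u\cup A)$$
satisfies $Y\sq Z$ and $C_Nr\lesssim\|Y\|$. We shall find $T\sq Y$. As
then $T\sq B$, to prove (ii) it is enough to show that $T\cap y'\sm z$
is negligible for each tube $y'$ of $x$. Below, $(z,x)$ is an
$r$-short pair with $j\notin P(z,x)$, the point $y'$ is a tube of $x$,
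and $\nu'=\nu(z,y')$.

\smallskip
{\em Case 1: $\|Y\cap D_m\|\ge\theta$ for some $m\ge0$.}
Consider the set
$$H=\{w\in X:\|w\sm A_m\|\le r'\},$$
which contains $o$ for large $\kappa_0$. By \eqref{eq:sets},
$\|y\cap H\sm A_m\|\lesssim r'$. Choose a point
$u_1\approx y\cap(u\cup H)$. Then
$$(y\sm u_1)\cap D_m\approx Y\cap D_m\sm H,$$
and for large $\kappa_1$ this set has size at least $C_{N-1}r'$. The
induction hypothesis for $A_m$ and the points $u_1,y$ gives a set
$T\sq Y\cap D_m\sm H$ of size at least $r'\ge r$. This proves (i).

If $m\ge\nu'+1$, then $y'\in H$ by \eqref{eq:top}, so $T\cap y'$ is
negligible. If $m\le\nu'-2$, then $T\sq A_{\nu'-1}\sm A$, so
$T\cap y'\sm z$ is negligible by \eqref{eq:sandwich}. In the remaining
cases $m\in\{\nu'-1,\nu'\}$, hence $j\notin P_m(z,y')$, and
$T\cap y'\sm z$ is negligible by the induction hypothesis. This
proves (ii).

\smallskip
{\em Case 2: $\|Y\cap D_m\|<\theta$ for all $m\ge0$.}
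Write $\tau=\tau_y$ and $\nu=\nu(u,y)$. For $m\ge\nu+1$ we have
$y\cap D_m\sq Y\cap D_m$ by \eqref{eq:sandwich}. By
Lemma~\ref{lem:coordinate}(i), for large $\kappa_2$,
\begin{equation}\label{eq:steps}
|\tau(m+1)-\tau(m)|\le R/8\qquad(m\ge\nu+1).
\end{equation}
Again by \eqref{eq:sandwich}, up to a negligible set $Y\cap A_{\nu+2}$
lies in the three layers $D_{\nu-1},D_\nu,D_{\nu+1}$, where $D_{-1}$ is
empty. Thus $\|Y\|\lesssim\|y\sm A_{\nu+2}\|+\theta$. Choose
$b\ge\nu+2$ with $y\in A_b$. For large $\kappa_3$,
Lemma~\ref{lem:coordinate}(ii) gives
$$|\tau(b)-\tau(\nu+1)|\ge(Q+1)R.$$
So there is an integer $i$ with residue $j$ such that $iR$ lies between
$\tau(\nu+1)$ and $\tau(b)$, at distance at least $R$ from $\tau(b)$.

By \eqref{eq:steps} there is $m$ with $\nu+1\le m<b$ and
$|\tau(m)-iR|\le R/8$. Let $m'\le b$ be the first index after $m$ with
$|\tau(m')-iR|>R/2$. Put $u'=g_{A_{m+1}}(y)$ and $v'=g_{A_{m'}}(y)$.
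Then
$$T\approx y\cap A_{m'}\sm A_{m+1}\sq Y.$$
Since $|\tau(m')-\tau(m+1)|\ge R/4$, Lemma~\ref{lem:coordinate}(i)
gives $\|T\|\ge r$ for large $\kappa_2$. This proves (i).

Put $l=\max\{m,\nu'-2\}$. By \eqref{eq:sandwich} applied to $y'$,
$$T\cap y'\sm z\ \sq\ y\cap y'\cap A_{m'}\sm A_{l+1}.$$
If $l\ge m'$, the right hand side is negligible. Let $l<m'$. Then
$|\tau(l)-iR|\le R/2$ by the choice of $m'$. On the other hand,
$|\tau_{y'}(l)-iR|>R$ by \eqref{eq:phase}, because $l\ge\nu'-2$ and
$j\notin P(z,x)$. Thus $|\tau_y(l)-\tau_{y'}(l)|>R/2$. For large
$\kappa_2$ this excludes the second alternative of
Lemma~\ref{lem:coordinate}(iii). Hence $y\cap y'\sq A_{l+1}$, and the
right hand side is again negligible. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:annuli}}\label{subsect:proofannuli}

Let $r\ge1$, and put $x^-=\bigwedge\ov B_r(x)$ for $x\in X$. By
Corollary~\ref{cor:meet}, all pairs $(x^-,x)$ are $r_1$-short, where
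$r_1\ge r$ is a constant multiple of $r$. Apply
Proposition~\ref{pro:phases} with $N=n$, $A=\{o\}$ and the scale $r_1$.
Here $A^{(n)}=X$, so $Z\approx v\sm u$. We define
$$X_j=\{x\in X:j\notin P(x^-,x)\},\qquad j\in\Z/Q\Z.$$
These sets cover $X$, because $q_n<Q$.

Let $x_0,\dots,x_k$ be an $r$-chain in $X_j$ with $d(x_0,x_k)>\La r$.
If the constant $\La$ is large, then, after reversing the chain if
necessary, the proposition applies to $u=x_0$, $v=x_k$ and $j$. Let
$T=v'\sm u'$ be the resulting set, and put
$f(x)=\mu(u'\wedge v',v',x)$. By \eqref{eq:proj},
$$d(f(x),f(x'))\asymp\|T\cap(x\sd x')\|.$$
Since $T\sq x_k\sm x_0$, we have $r\lesssim d(f(x_0),f(x_k))$.

If $x,x'$ are neighbors in the chain, in either order, then
$x^-\sq x'$. So $T\cap x\sm x'\sq T\cap x\sm x^-$, which is negligible
because $x\in X_j$. Thus $d(f(x_i),f(x_{i+1}))=O(1)$ for every $i$. The
triangle inequality now gives $r\le Ck+C$ with $C$ independent of $r$
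and $k$. For $r>2C$ this implies $k>r/(2C)$, and the theorem holds with
$\ep=1/(2C)$.
\qed

\section{Radial projections}\label{sect:radial}

\subsection{Contraction of an annulus}

\begin{pro}\label{pro:radial}
There is a constant $\alpha$ such that, for every sufficiently large
$r$, the sets $X_j$ of Theorem~\ref{thm:annuli} admit maps
$p_j:X_j\to X$ with
\begin{itemize}
\item[(i)] $d(x,p_j(x))\le\alpha r$ for all $x\in X_j$;
\item[(ii)] $d(p_j(x),p_j(x'))\le\alpha$ for all $x,x'\in X_j$ with
$d(x,x')\le r$.
\end{itemize}
\end{pro}

As in the proof of property~A in \cite{SW}, we use a nested family of
sets whose index is shifted when $x$ moves.

\begin{proof}
Put $k=\lfloor\ep r\rfloor$, and fix an integer
$\kappa\ge2(\La+1)/\ep$. For large $r$ we have $\kappa k\ge(\La+1)r$.
For $x\in X_j$, let $V_t(x)$ be the set of ends of the $r$-chains in
$X_j$ that start at $x$ and have at most $t$ steps. Then $V_0(x)=\{x\}$,
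and $V_k(x)\sub\ov B_{\La r}(x)$ by Theorem~\ref{thm:annuli}. Put
$$U(x)=\bigcup_{t=0}^k\ov B_{\kappa(k-t)}(V_t(x))\sub X.$$
This set contains $x$ and has diameter $\lesssim r$.

Let $x'\in X_j$ and $d(x,x')\le r$. Then $V_t(x)\sub V_{t+1}(x')$.
Since $d$ is a path metric, for $t<k$ the $t$-th term of $U(x)$ lies in
the closed $\kappa$-neighborhood of the $(t+1)$-st term of $U(x')$. For
the last term we have
$$V_k(x)\sub\ov B_{(\La+1)r}(x')\sub\ov B_{\kappa k}(x')\sub U(x').$$
By symmetry, the Hausdorff distance between $U(x)$ and $U(x')$ is at
most $\kappa$, which does not depend on $r$. By
Corollary~\ref{cor:meet}, the map $p_j(x)=\bigwedge U(x)$ has the
required properties.
\end{proof}

\begin{thm}\label{thm:general}
Let $X$ be a connected graph with a coarse median of rank at most $n$.
There is a constant $\alpha$ such that, if $X$ has a uniformly bounded
covering of $\alpha$-multiplicity at most $m$, then
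$\andim X\le Q(n)m-1$. In particular,
$$\andim X+1\le Q(n)(\asdim X+1).$$
\end{thm}

\begin{proof}
Take $\alpha$ from Proposition~\ref{pro:radial}, and let $\mathcal V$
be such a covering, with members of diameter at most $D$. For large
$r$, consider the covering of $X$ by the sets
$$p_j^{-1}(V),\qquad j\in\Z/Q\Z,\quad V\in\mathcal V.$$
Their diameters are at most $D+2\alpha r\le(2\alpha+1)r$. If $S\sub X$
has diameter at most $r$, then $p_j(S\cap X_j)$ has diameter at most
$\alpha$, so it meets at most $m$ members of $\mathcal V$. Hence the
new covering has $r$-multiplicity at most $Qm$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsect:proofmain}

By Theorem~\ref{thm:rank} the rank is finite, so
Theorem~\ref{thm:general} applies. Since the valence is bounded, the
covering of $X$ by its points has finite $\alpha$-multiplicity. Thus
$\andim X<\infty$. The inequality $\asdim X\le\andim X$ is immediate
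from the definitions.
\qed

\begin{rem}
The bound obtained is far from sharp. No bound in terms of the rank
alone is possible, because hyperbolic groups have rank at most one and
arbitrarily large asymptotic dimension. The estimate of \cite{Bu} is
additive: the radial direction costs exactly one dimension. It would be
interesting to have an additive estimate in higher rank, and to know
whether $\andim G=\asdim G$ for every coarse median group $G$.
\end{rem}

\end{document}
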